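\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{question}[theorem]{Question}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
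\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Locally symmetric structures on the moduli spaces of tuples of hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which GIT moduli spaces of tuples of hypersurfaces in $\bP^n$, $n\geqslant 2$, are uniformized in codimension one by an irreducible bounded symmetric domain, with branching only along the discriminant. Exactly $31$ types occur. The uniformization is not assumed to come from Hodge theory. We prove that it always does: it is given by periods of cyclic covers, with weights satisfying a Calabi--Yau condition and an integrality condition of Deligne--Mostow type. This part of the argument extends to divisors on flag varieties.
\end{abstract}

\maketitle

\section{Introduction}
A few moduli spaces have two constructions, one as a quotient in Geometric Invariant Theory (GIT) and one as an open subset of a locally symmetric variety $\calD/\Gamma$. Gallardo, Martinez-Garcia and Zhang \cite{GMZ} showed that triples formed by a plane quartic and two lines have this property. Other examples are points on the line \cite{DM}, plane sextics \cite{Sha}, six lines \cite{MSY}, plane quartics \cite{Kon}, a quintic and a line \cite{Laz09}, cubics of dimension two, three and four \cite{ACT02, ACT11, LS, Laz10, Loo09}, and the cases in \cite{LPZ, YZ1, YZ2}. Each of these spaces parametrizes tuples of hypersurfaces, and each was found by attaching a suitable auxiliary variety to the tuple. This leaves two problems. Could a moduli space of tuples be locally symmetric for a reason unrelated to such a construction? And what is the complete list? In this article we solve both for $n\geqslant2$, in the setting where the two constructions agree in codimension one.

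A tuple of \emph{type} $(n;d_1,\ldots,d_k)$ consists of labeled hypersurfaces $X_i=\{f_i=0\}\subset\bP^n$ of degrees $d_1\geqslant\cdots\geqslant d_k$. Let $N$ be the dimension of the GIT quotients $\overline{\calM}(\vec t\,)$ of such tuples. The tuples without simple normal crossings form, in codimension one, a union of discriminants $\Delta_I$, where $I\subset\{1,\ldots,k\}$ records the hypersurfaces involved. A \emph{uniformization} is, roughly, an \'etale map of orbifolds from the moduli space to $\calD/\Gamma$, with $\calD$ irreducible. It must be defined on a set of stable tuples whose complement has codimension at least two, and the moduli space may be given an arbitrary orbifold order $p_I\geqslant1$ along $\Delta_I$ (Definition \ref{def:unif}). We require neither injectivity nor arithmeticity. In Section \ref{sec:unif} we show that every uniformization is a period map.

\begin{theorem}[Theorem \ref{thm:periods} and Lemma \ref{lem:nilpotent}]\label{thm:A}
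Let $n\geqslant2$. For every uniformization of type $(n;d_1,\ldots,d_k)$ there are rational numbers $\mu_i>0$ with $\sum d_i\mu_i=n+1$ such that the homogeneous coordinates of the map to $\calD$ are integrals
$$\int_\gamma f_1^{-\mu_1}\cdots f_k^{-\mu_k}\,\Omega,\qquad \Omega=\sum_j(-1)^jx_j\,dx_0\wedge\cdots\widehat{dx_j}\cdots\wedge dx_n,$$
over twisted cycles $\gamma$. The weights $\mu$ determine the map. For every discriminant $\Delta_I$ such that $I$ contains all $i$ with $\mu_i\in\bZ$, we have $p_I\geqslant2$ and
$$\frac{n+|I|-1}{2}-\sum_{i\in I}\mu_i=\frac1{p_I}.$$
\end{theorem}

For $n=1$ and $|I|=2$ the last formula is the condition INT of \cite{DM}. So Theorem \ref{thm:A} is a converse to the Deligne--Mostow construction in higher dimension. The idea of the proof is as follows. A second derivative of the uniformizing map has a pole along $\Delta_I$, and the polar part depends only on the conormal direction of $\Delta_I$. By projective duality all these directions lie on one cone, which is cut out by quadrics. Each such quadric therefore produces a regular vector field of negative degree, and this must vanish. The resulting equations form a tautological system in the sense of Lian, Song and Yau \cite{LSY}.

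In Section \ref{sec:Pn} we solve the numerical conditions and construct a uniformization for every type that survives.

\begin{theorem}[Propositions \ref{prop:list} and \ref{prop:exist}]\label{thm:B}
Let $n\geqslant2$. A type admits a uniformization if and only if it is one of the $31$ types in Table \ref{tab}. For $N\geqslant4$ the table lists all uniformizations, up to relabeling hypersurfaces of equal degree, and each has monodromy in an arithmetic group over $\bZ$, $\bZ[i]$ or $\bZ[\zeta_3]$.
\end{theorem}

\begin{table}[ht]
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{ccccl}
\hline
$n$ & degrees & $N$ & $\calD$ & weights $\mu$\\
\hline
2 & the $11$ partitions of $6$ & $4$ to $19$ & IV & $(\frac12,\ldots,\frac12)$\\
2 & $(4)$ & 6 & ball & $(\frac34)$\\
2 & $(3,1)$ & 3 & ball & $(\frac56,\frac12)$\\
2 & $(4,1)$ & 8 & ball & $(\frac23,\frac13)$\\
2 & $(3,2)$ & 6 & ball & $(\frac23,\frac12)$, $(\frac12,\frac34)$\\
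2 & $(3,1,1)$ & 5 & ball & $(\frac23,\frac12,\frac12)$, $(\frac23,\frac23,\frac13)$, $(\frac34,\frac12,\frac14)$\\
2 & $(2,2,1)$ & 4 & ball & $(\frac23,\frac23,\frac13)$, $(\frac12,\frac34,\frac12)$, $(\frac12,\frac23,\frac23)$\\
2 & $(2,1,1,1)$ & 3 & ball & $(\frac34,\frac12,\frac12,\frac12)$\\
2 & $(1^5)$ & 2 & ball & $(\frac35,\ldots,\frac35)$\\
\hline
3 & $(4)$ & 19 & IV & $(1)$\\
3 & $(3,2)$, $(3,1,1)$, $(2,1^4)$ & 13, 10, 6 & IV & $(1,\frac12,\ldots,\frac12)$\\
3 & $(3)$ & 4 & ball & $(\frac43)$\\
3 & $(3,1)$ & 7 & ball & $(\frac76,\frac12)$, $(\frac54,\frac14)$\\
3 & $(1^6)$ & 3 & ball & $(\frac23,\ldots,\frac23)$\\
\hline
4 & $(3)$ & 10 & ball & $(\frac53)$\\
4 & $(3,1)$ & 14 & IV & $(\frac32,\frac12)$\\
4 & $(1^7)$ & 4 & ball & $(\frac12,\frac34,\ldots,\frac34)$\\
\hline
5 & $(3)$ & 20 & IV & $(2)$\\
5 & $(1^8)$ & 5 & ball & $(\frac34,\ldots,\frac34)$\\
\hline
\end{tabular}
\medskip
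\caption{The types which admit a uniformization. Here $1^j$ stands for $j$ hyperplanes. For $N\leqslant3$ only one choice of weights is shown.}
\label{tab}
\end{table}

In particular $N\leqslant20$, with equality only for cubic fourfolds, and tuples of plane curves of total degree at least $7$ are never uniformized. For hyperplanes we obtain the following.

\begin{corollary}[Corollary \ref{cor:arr}]\label{cor:C}
Let $n\geqslant2$, $k\geqslant n+4$ and $(n,k)\neq(2,6)$. Let $\overline{\calM}$ be the GIT quotient of $k$ labeled hyperplanes in $\bP^n$ with equal weights. No open subset of $\overline{\calM}$ with complement of codimension at least two has an open embedding into a quotient $\calD/\Gamma$ such that $\calD$ is irreducible and $\calD\to\calD/\Gamma$ is unramified over the arrangements in general position.
\end{corollary}

We end with some comments on earlier work. For $k=2n+2$, Dolgachev conjectured that the periods of Calabi--Yau double covers uniformize this space. This was disproved in \cite{GSSZ, SXZ}; see also \cite{SYY}. Those articles, like the classification of cyclic covers of ball type in \cite{YZ3}, examine a given variation of Hodge structure or hypergeometric system, whereas here none is given. For nine or more weighted points on the line, Nakano and Matsukawa \cite{NM} show that the GIT quotient is not the Baily--Borel compactification of any arithmetic ball quotient. Recovering a uniformizing equation from its singularities is an idea that goes back to Riemann and Picard, and it is developed for complements of linear arrangements in \cite{CHL}. For $k=1$, the solutions of a tautological system are described in \cite{HLZ, GRSSW}. Many entries of Table \ref{tab} come from the articles cited above. The new point is that nothing else occurs.

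Our definition leaves out structures which contract a discriminant, such as the period map of plane quartics to $\mathcal A_3$. It also leaves out those which branch along further divisors, such as the one induced by \cite{Kon} on seven lines.

\section{Uniformizations of GIT quotients}\label{sec:unif}

\subsection{Tuples of divisors on a flag variety}
The proofs are no harder for a general flag variety, so we work in that setting. Let $G$ be a simply connected semisimple complex group, $Y$ a flag variety of $G$ of dimension $n\geqslant2$, and $L_1,\ldots,L_k$ ample line bundles on $Y$. Put
$$V_i=H^0(Y,L_i),\qquad V=\bigoplus V_i,\qquad \calR=\prod\bP(V_i),\qquad N=\dim\calR-\dim G.$$
The torus $T=(\bC^*)^k$ scales the summands of $V$. An element $f=(f_1,\ldots,f_k)$ defines divisors $X_i$, whose sum we denote by $X$. Let
$$S=\bigoplus_{a\in\bZ_{\geqslant0}^k}S_a,\qquad S_a=H^0\Big(Y,\sum a_iL_i\Big),\qquad Z=\Spec S.$$
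By Kostant's theorem, $S$ is generated by $V$ with quadratic relations \cite[\S3.5]{BK}. Thus $Z\subset V^*$ is a cone whose ideal is generated by quadrics.

The variety $Z\setminus\{0\}$ is the complement of the zero section in $\bigoplus L_i^{-1}$. If $y_1,\ldots,y_k$ are fiber coordinates, its $(G\times T)$-orbits are the strata $Z_I=\{y_i\neq0\Leftrightarrow i\in I\}$. The vector fields given by $\fg\oplus\ft$ generate the sheaf of vector fields logarithmic along $\prod y_i=0$.

An element $f\in V$ is a function $F=\sum y_if_i$ on $Z$. The divisor $X$ fails to have simple normal crossings exactly when $F$ has a critical point on some $Z_I$. We call $I$ \emph{admissible} if the dual variety of $\overline{Z}_I$ is a hypersurface. We write $\Delta_I$ for this hypersurface, in $V$ or in $\calR$, and also for its equation. Let $\Delta=\bigcup\Delta_I$. By biduality, $\Delta_I$ and $\overline Z_I$ have the same conormal variety, and for general $f\in\Delta_I$ the critical ray of $F|_{Z_I}$ is transversally nondegenerate \cite[Ch.~1]{GKZ}. In particular, the polynomial $\Delta_I$ involves $f_i$ if and only if $i\in I$.

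\begin{definition}\label{def:unif}
A \emph{uniformization} consists of the following data.
\begin{enumerate}
\item An invariant Zariski open set $\calR_0\subset\calR$ whose complement has codimension at least two, and which consists of $\vec t$-stable points for some linearization $\vec t\in\bQ_{>0}^k$.
\item An irreducible bounded symmetric domain $\calD$ of dimension $N\geqslant1$, and a multivalued holomorphic map $\calP\colon\calR_0\setminus\Delta\to\calD$ with monodromy in a lattice $\Gamma$. Its branches are submersions, locally constant on $G$-orbits.
\item Integers $p_I\geqslant1$ with the following property. If $(z,z_2,\ldots)$ are coordinates at a point of $\Delta_I\cap\calR_0$ with $\Delta=\{z=0\}$, then $\calP$ extends to a submersion into $\calD$ on the \emph{root cover}, with coordinates $(z^{1/p_I},z_2,\ldots)$.
\end{enumerate}
\end{definition}

We shrink $\calR_0$ so that $\Delta\cap\calR_0$ is smooth and the tuples in $\calR_0\setminus\Delta$ have simple normal crossings. Let $V_0\subset V$ be the preimage of $\calR_0$. Both sets are simply connected. The discreteness of $\Gamma$ is not used in this section. We make the following assumption, which is automatic for $Y=\bP^n$ by Lemma \ref{lem:nilpotent}:
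\begin{equation}\label{eq:N}
\{f\in V\mid ef=0\text{ for some nilpotent }0\neq e\in\fg\}\quad\text{has codimension at least }3.\tag{$*$}
\end{equation}

\subsection{The normalized developing map}
Fix a uniformization. If all $p_I=1$, then $\calP$ is a bounded holomorphic map on $\calR_0$ and hence constant. So some $p_I>1$, and the corresponding local monodromy has finite order and fixes a divisor of $\calD$. By \cite{Got, Mes}, the only irreducible domains with such an automorphism are the balls and the domains of type IV. In type IV the automorphism is induced by a real reflection, so $p_I\leqslant2$.

\begin{notation}
For a ball, let $W=\bC^{N+1}$ with a Hermitian form $h$ of signature $(1,N)$, and put $m=N+1$. For type IV with $N\geqslant3$, let $W=\bC^{N+2}$ with a real symmetric form $(\ ,\ )$ of signature $(2,N)$, and put $h(u)=(u,\bar u)$ and $m=N$. In both cases $\calD\subset\bP(W)$, and $-\log h$ is a potential for the invariant K\"ahler metric.

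The cone over $\calD$ has a standard holomorphic volume form: the constant one for the ball, and its residue on $(u,u)=0$ in type IV. Let $\sigma$ be its contraction with the Euler field. Then $(gu)^*\sigma=g^m\,u^*\sigma$ for any map $u$ to the cone and any unit $g$.

Let $\eta$ be the $N$-form on $V$ obtained by contracting a constant volume form with a basis of $\fg\oplus\ft$. It is $G$-invariant, has degree $\dim V_i$ in $f_i$, and has no zeros on $V_0$.
\end{notation}

\begin{lemma}\label{lem:lift}
The map $\calP$ lifts to a multivalued holomorphic map $u\colon V_0\setminus\Delta\to W$ with the following properties.
\begin{enumerate}
\item The monodromy of $u$ is linear and preserves $h$. In type IV it also preserves $(\ ,\ )$.
\item The map $u$ is $\fg$-invariant and homogeneous of degree $-\mu_i$ in $f_i$, where
\begin{equation}\label{eq:degree}
m\mu_i=\sum_I\Big(1-\frac1{p_I}\Big)\deg_i\Delta_I-\dim V_i.
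\end{equation}
\item If $p_I=1$, then $u$ is holomorphic and nonzero along $\Delta_I$. If $p_I>1$, then locally $u=a+z^{1/p_I}\varepsilon$. Here $z$ is a local equation of $\Delta_I$, $W=\varepsilon^\perp\oplus\bC\varepsilon$, and $a$ is holomorphic with nonzero values in $\varepsilon^\perp$.
\end{enumerate}
\end{lemma}
\begin{proof}
We normalize the local lifts of $\calP$ by
\begin{equation}\label{eq:wronskian}
u^*\sigma=\prod_I\Delta_I^{1/p_I-1}\cdot\eta .
\end{equation}
For any local lift, each side is a unit times a volume form on the local space of $(G\times T)$-orbits. This remains true on the root covers. So \eqref{eq:wronskian} has solutions, they are unique up to $m$-th roots of unity, and they are holomorphic and nonzero on the root covers. Uniqueness gives (2). It also shows that the monodromy is linear and preserves $h$.

Let $p_I>1$ and $w=z^{1/p_I}$. The local monodromy fixes the values of $u$ on $w=0$. These span the hyperplane $\varepsilon^\perp$ of the fixed divisor, so the local monodromy is a reflection in $\varepsilon$. Write $u=a+\beta\varepsilon$. Then $a$ is invariant, and $\beta$ vanishes to first order on $w=0$ because $\calP$ is a submersion. Replacing $z$ by $\beta^{p_I}$ gives (3). Finally, $\pi_1(V_0\setminus\Delta)$ is generated by meridians, so the monodromy group is generated by reflections. This completes (1).
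\end{proof}

\begin{lemma}\label{lem:positive}
The following statements hold.
\begin{enumerate}
\item If $\calP$ has trivial monodromy along a rational curve in $\calR_0$, not necessarily complete and not contained in $\Delta$, then the curve lies in one $G$-orbit.
\item The monodromy along a general line in any factor $\bP(V_i)$ is nontrivial, and $\mu_i>0$.
\item The monodromy representation on $W$ is irreducible.
\end{enumerate}
\end{lemma}
\begin{proof}
In (1), $\calP$ is bounded on the complement of a finite set in $\bP^1$, hence constant. So the curve is tangent to the foliation of $\calR_0$ by orbits, and lies in a leaf.

A general line as in (2) is contained in $\calR_0$. It is not contained in an orbit, because orbits with finite stabilizer are affine. So $\calP$ is nonconstant and has nontrivial monodromy on it. The function $-\log h(u)$ is continuous and plurisubharmonic on $V_0$. On the line it defines a metric on $\calO(\mu_i)$ whose curvature is semipositive and nonzero. Hence $\mu_i>0$.

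The local system $W$ is a polarized complex variation of Hodge structure on a quasi-projective variety, with top Hodge piece $\bC u$. By \cite[1.12--1.13]{Del87} it is a direct sum of variations with irreducible monodromy. One summand contains $u$, and the values of $u$ span $W$. This gives (3).
\end{proof}

\subsection{The differential equations}
Extend $\mu$ to the character $(\xi,s)\mapsto\sum\mu_is_i$ of $\fg\oplus\ft$. Let $\fg'$ be its kernel and $G'\subset G\times T$ the corresponding connected algebraic subgroup. Write $|\mu|=\sum\mu_i$. At a point $f\in V_0\setminus\Delta$, the differential $du$ has kernel $\fg'f$, and its image is the tangent space of the cone over $\calD$.

\begin{lemma}\label{lem:codim3}
The points of $V$ with infinite stabilizer in $G'$ form a set of codimension at least $3$.
\end{lemma}
\begin{proof}
By \eqref{eq:N}, it is enough to treat $G\cdot V^\rho$ for a nontrivial one-parameter subgroup $\rho\colon\bC^*\to G'$. There are finitely many such sets. As $\dim V_i\geqslant3$, we may assume that $V^\rho\cap V_i\neq0$ for all $i$. Then $\rho$ has nontrivial image in $G$. Let $r_i$ be the weights of its image in $T$. After inverting $\rho$ we have $\sum t_ir_i\geqslant0$. Let $V^{\leqslant0}$ be the sum of the nonpositive weight spaces of $\rho$. By the Hilbert--Mumford criterion, $G\cdot V^{\leqslant0}$ misses $V_0$, so it has codimension at least two.

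For general $x\in V^\rho$, the codimension of $G\cdot V^\rho$ is the dimension of $B=V/(\fg x+V^\rho)$. The part of $B$ of positive weight is $V/(\fg x+V^{\leqslant0})$, which has dimension at least two. Suppose that $\dim B=2$. Lift $B$ to a $\rho$-stable plane $\Pi\subset V$ with positive weights. The map
$$G\times V^\rho\times\Pi\to V,\qquad (g,x,\pi)\mapsto g(x+\pi),$$
is a submersion at $(1,x,0)$ for general $x$. Since $\rho$ contracts $\Pi$, it is then a submersion along $G\times\{x\}\times\Pi$. So for general $x$ the plane $x+\Pi$ is not contained in $\Delta$, and meets $V\setminus V_0$ in a finite set. This set is $\rho$-stable, so $x+(\Pi\setminus0)\subset V_0$.

On this punctured plane $-\log h(u)$ is continuous, plurisubharmonic and $\rho$-invariant. It attains a maximum and is therefore constant. Hence $\calP$ is constant there, and the punctured plane maps into one orbit of $\calR_0$. The orbit is affine, so by Hartogs' theorem it contains the image of $x$. This is impossible, because $\rho$ fixes $x$.
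\end{proof}

For $P\in\Sym V$ we denote by $P(\partial)$ the corresponding operator with constant coefficients on $V$. The next proposition is the main step.

\begin{proposition}\label{prop:box}
If $q\in\Sym^2V$ vanishes on $Z$, then $q(\partial)u=0$.
\end{proposition}
\begin{proof}
Let $\calT$ be the cokernel of the action map $\fg'\otimes\calO_V\to V\otimes\calO_V$. On $V_0$ it is a vector bundle of rank $N+1$. We claim that $q(\partial)u=du(s)$ for a unique holomorphic section $s$ of $\calT$ on $V_0$.

First consider a point of $\Delta_I$ with $p_I>1$. Write $u=a+z^\kappa\varepsilon$ with $\kappa=1/p_I$. Along $\Delta_I$ the covector $dz$ lies in $Z$, by biduality. So $q(dz)$ is divisible by $z$, and
$$q(\partial)u=q(\partial)a+\kappa z^{\kappa-1}\Big(q(\partial)z+(\kappa-1)\frac{q(dz)}{z}\Big)\varepsilon$$
is a section of the free module $\Lambda=(\calO\otimes\varepsilon^\perp)\oplus\calO z^{\kappa-1}\varepsilon$. The differential of $u$ defines a map
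$$du\colon\calT\to\Lambda,\qquad v\mapsto\partial_va+\kappa(\partial_vz)z^{\kappa-1}\varepsilon .$$
This map is injective on the fibers over $\Delta_I$. Indeed, a vector in the kernel is tangent to $\Delta_I$ and annihilates $u|_{\Delta_I}=a|_{\Delta_I}$, so it lies in $\fg'f$ by Definition \ref{def:unif}(3).

For a ball, $\Lambda$ has rank $N+1$, so $du$ is an isomorphism. At all other points of $V_0$ it is an isomorphism onto $\calO\otimes W$. The claim follows in this case, since uniqueness makes $s$ single-valued.

In type IV we have $\kappa=\frac12$, so pairing with $u$ is a surjection $\Lambda\to\calO$. Its kernel has rank $N+1$ and contains $du(\calT)$, so it equals $du(\calT)$. Likewise $du(\calT)=u^\perp$ at all other points. The function $(u,q(\partial)u)$ is thus single-valued and holomorphic on $V_0$. It extends to $V$ and has degree $-2|\mu|-2<0$, so it vanishes. This proves the claim in type IV.

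By homogeneity, $s$ is a section over $\bP(V_0)\subset\bP(V)$ of the cokernel $\calT(-1)$ in
$$0\to\fg'\otimes\calO(-2)\to V\otimes\calO(-1)\to\calT(-1)\to0 .$$
By Lemma \ref{lem:codim3}, this is a sequence of vector bundles on an open set whose complement has codimension at least three. The section $s$ extends to that open set by Hartogs' theorem, and the open set contains a general plane. Since $H^0(\bP^2,\calO(-1))=H^1(\bP^2,\calO(-2))=0$, we get $s=0$.
\end{proof}

Thus $u$ solves the \emph{tautological system} $\tau_\mu$: it is annihilated by the ideal of $Z$, and by $\partial_{\xi f}+\mu(\xi)$ for all $\xi\in\fg\oplus\ft$.

\subsection{The uniformization is a period map}
For a solution $u$ of $\tau_\mu$ and $P\in S$, the function $\langle P\rangle=P(\partial)u$ is well defined. We extend $\langle\ \rangle$ linearly over functions of $f$. Each $\xi\in\fg\oplus\ft$ acts on $S$ as a derivation, and $[P(\partial),\partial_{\xi f}]=(\xi P)(\partial)$. Applying $P(\partial)$ to the first order equations gives
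\begin{equation}\label{eq:parts}
\langle P\cdot\xi F+\xi P+\mu(\xi)P\rangle=0 .
\end{equation}
For $k=1$ the next proposition is essentially contained in \cite{HLZ, GRSSW}.

\begin{proposition}\label{prop:periods}
The map $P\mapsto\langle P\rangle$ is injective on $S$, and $\sum\mu_iL_i=-K_Y$ in $\operatorname{Pic}(Y)_\bQ$. Let $f^{-\mu}\Omega$ be the multivalued volume form on $Y\setminus X$ which corresponds to $\prod f_i^{-\mu_i}$ under this equality. Then each coordinate of $u$ is the integral of $f^{-\mu}\Omega$ over a twisted cycle.
\end{proposition}
\begin{proof}
For $\xi\in\ft$ and $P\in S_a$, equation \eqref{eq:parts} reads
\begin{equation}\label{eq:euler}
\langle P\,y_if_i\rangle=-(a_i+\mu_i)\langle P\rangle .
\end{equation}
By \eqref{eq:parts}, the kernel of $\langle\ \rangle$ is a $(G\times T)$-stable ideal of $S$. If it is nonzero, its zero set misses the open orbit, so it contains $(V_1\cdots V_k)^r$ for some $r$. But $\langle\prod(y_if_i)^r\rangle$ is a nonzero multiple of $u$, by \eqref{eq:euler} and $\mu_i>0$. So the kernel is zero.

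Let $c$ be a point of the open orbit and let $\xi$ lie in the Lie algebra of its stabilizer. There is a relation $\sum P_\alpha\xi_\alpha=0$ between vector fields on $Z$, with $P_\alpha\in S$, $\xi_\alpha\in\fg\oplus\ft$ and $\sum P_\alpha(c)\xi_\alpha=\xi$. Summing \eqref{eq:parts} and using injectivity, we get $\sum(\xi_\alpha P_\alpha+\mu(\xi_\alpha)P_\alpha)=0$. Comparing with the divergence of the relation at $c$ gives $\mu(\xi)=\operatorname{tr}(\xi\,|\,T_c^*Z)$.

The stabilizer of $c$ is isomorphic to the parabolic subgroup fixing the image of $c$ in $Y$. On its Lie algebra, the trace is the character of $K_Y$, and $\mu$ is the character of $-\sum\mu_iL_i$. This proves the second assertion.

Now fix $f\in V_0\setminus\Delta$. For $P\in S_a$ we have
$$P(\partial)(f^{-\mu}\Omega)=c_aPf^{-a-\mu}\Omega,\qquad c_a=\prod_i(-1)^{a_i}\mu_i(\mu_i+1)\cdots(\mu_i+a_i-1)\neq0 .$$
Every twisted algebraic $n$-form on the affine variety $Y\setminus X$ can be written as $Pf^{-a-\mu}\Omega$. Define $\psi(Pf^{-a-\mu}\Omega)=\langle P\rangle(f)/c_a$. By \eqref{eq:euler} this does not depend on the expression of the form. By \eqref{eq:parts}, $\psi$ vanishes on Lie derivatives along $\fg$. These span the exact forms, since $\fg$ generates $T_Y$. By the comparison theorem \cite[II.6]{Del70}, $\psi$ is integration over a $W$-valued twisted cycle $\gamma$. Then $u$ and $\int_\gamma f^{-\mu}\Omega$ have the same Taylor series at $f$.
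\end{proof}

\subsection{The exponents along the discriminant}
When $\sum\mu_iL_i=-K_Y$, the open orbit of $Z$ carries a multivalued volume form $\omega$ with Lie derivatives $L_\xi\omega=\mu(\xi)\omega$. Locally $\omega$ is the product of $\bigwedge y_i^{\mu_i-1}dy_i$ with a volume form on $Y$. Taking divergences with respect to $\omega$, we can rewrite \eqref{eq:parts} as
\begin{equation}\label{eq:div}
\langle\theta F+\dv\theta\rangle=0\qquad\text{for }\theta=\sum P_\alpha\xi_\alpha .
\end{equation}
For admissible $I$ put
$$\mu_I=\sum_{i\in I}\mu_i,\qquad\kappa_I=\frac{n+|I|-1}2-\mu_I .$$
These are the exponents of Leray and Pham \cite{Pha}. We derive them directly from the equations. A \emph{Nilsson germ} along $z=0$ is a finite sum of terms $z^\alpha(\log z)^jb$ with $\alpha\in\bQ$ and $b$ holomorphic.

\begin{lemma}\label{lem:exponent}
Suppose that $\sum\mu_iL_i=-K_Y$. Let $v$ be a Nilsson germ at a general point of $\Delta_I$ which solves $\tau_\mu$. If $v$ is not holomorphic, its leading exponent modulo holomorphic germs is $\kappa_I$. If $\kappa_I\notin\bZ$, then $v=a+z^{\kappa_I}b$ with $a$ and $b$ holomorphic.
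\end{lemma}
\begin{proof}
Choose $\ell\in V_i$, with $i\in I$, which does not vanish on the critical ray. Let $Z'=\{\ell=1\}\subset Z$. For $f$ near the given point, $F$ has a nondegenerate critical point $c=c(f)$ on $Z'\cap Z_I$, a variety of dimension $s=n+|I|-1$. The critical value $z=F(c)$ is a local equation of $\Delta_I$, and $\partial_gz=g(c)$ for $g\in V$. If we complete $z$ by linear coordinates on $V/\bC\ell$, then $\partial_\ell=\partial_z$.

Let $\calN$ be the space of Nilsson germs modulo holomorphic germs, filtered by the exponent $\alpha$. The operator $\partial_z$ is invertible on $\calN$. So $\langle P\rangle=P(\partial)v\in\calN$ is defined for $P\in\calO\otimes S[1/\ell]$, where $\calO$ is the ring of holomorphic germs in $f$. Equations \eqref{eq:parts} and \eqref{eq:div} remain valid, because for constant coefficients $\partial_\ell$ sends the left side of \eqref{eq:parts} for $P$ to the one for $\ell P$. If $P$ has total degree zero, then $P(\partial)$ preserves the filtration and acts on leading terms as multiplication by $P(c)$.

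Choose algebraic local coordinates $w_1,\ldots,w_s$ and $y_j$ ($j\notin I$) on $Z'$, and translate the $w_r$ by functions of $f$ so that $c$ is the origin. Give the $w_r$ weight one and the $y_j$ weight two. Then
$$F-z=Q(w)+\sum_{j\notin I}b_jy_j+(\text{terms of weight}\geqslant3),$$
with $Q$ nondegenerate. The $b_j$ are units, because the point of $\Delta_I$ is general. The functions $\partial F/\partial w_r$ and $y_j\,\partial F/\partial y_j$ therefore generate the weight filtration of the local ring. Hence there is a logarithmic vector field
$$\theta=\frac12\sum_r w_r\frac{\partial}{\partial w_r}+\sum_{j\notin I}y_j\frac{\partial}{\partial y_j}+(\text{terms of positive weight})$$
with $\theta F=F-z$ on $Z'$. Extend it to $Z$ with degree zero and $\theta\ell=0$. Then $\theta F=F-z\ell$, the field $\theta$ vanishes at $c$, and $(\dv\theta)(c)=\frac s2+\sum_{j\notin I}\mu_j$.

Choose $A\in\calO\otimes S[1/\ell]$ of degree zero with $A(c)\neq0$, such that $A\theta=\sum P_\alpha\xi_\alpha$ with $P_\alpha\in\calO\otimes S[1/\ell]$. Equation \eqref{eq:parts} for the Euler field gives $\langle AF\rangle=-|\mu|\langle A\rangle$. So \eqref{eq:div} for $A\theta$ becomes
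$$z\langle A\ell\rangle=\langle\dv(A\theta)\rangle-|\mu|\langle A\rangle .$$
On the leading term $\bar v$ of $v$ this says that $(z\partial_z-\kappa_I)\bar v=0$, which proves the first assertion.

For the second, decompose $v$ into generalized eigenvectors of the local monodromy. These are again solutions. Those with eigenvalue other than $\lambda=e^{2\pi i\kappa_I}$ are holomorphic by the first assertion. The remaining one has no logarithm in its leading term. Applying the monodromy minus $\lambda$ to it gives a solution of exponent larger than $\kappa_I$, which must vanish. So that component has the form $z^{\kappa_I}b$.
\end{proof}

\begin{theorem}\label{thm:periods}
Assume \eqref{eq:N}. For every uniformization, $\calD$ is a ball or a domain of type IV, and there are rational numbers $\mu_i>0$ such that:
\begin{enumerate}
\item $\sum\mu_iL_i=-K_Y$, and $\calP=[u]$ where the coordinates of $u$ are periods of $f^{-\mu}\Omega$;
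\item if $I$ is admissible and $\mu_j\notin\bZ$ for all $j\notin I$, then $p_I\geqslant2$ and $\kappa_I=1/p_I$;
\item $\mu$ determines $u$ up to a linear isomorphism.
\end{enumerate}
\end{theorem}
\begin{proof}
Part (1) is Proposition \ref{prop:periods}. If $p_I>1$, then $z^{1/p_I}$ is a coordinate of $u$, so $\kappa_I=1/p_I$ by Lemma \ref{lem:exponent}. For (2) it remains to exclude $p_I=1$.

Let $M$ be the module generated by a germ of $u$ over the Weyl algebra of $V$. It is a quotient of $\tau_\mu$, which is holonomic because $Z$ has finitely many orbits \cite{Hot}. Let $\widehat M$ be its Fourier transform, that is, the same module viewed on $V^*$. The annihilator of $u$ is a homogeneous left ideal, and a homogeneous operator has the same principal symbol for the order filtrations on $V$ and on $V^*$. So $M$ and $\widehat M$ have the same characteristic variety in $V\times V^*$, up to a sign in one factor (cf.\ \cite{Bry}).

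By Proposition \ref{prop:periods} and \eqref{eq:parts}, we have $Su\cong S\omega$, with $\partial_{\xi f}$ acting as $-L_\xi$. So $\widehat M$ has support $Z$. Under Kashiwara's equivalence its restriction to the open orbit is the rank one connection generated by $\omega$, and the minimal extension of this connection is a composition factor of $\widehat M$. Near $Z_I$ the connection has nontrivial monodromy about each divisor $y_j=0$, $j\notin I$. Hence the characteristic variety of its minimal extension contains the conormal bundle of $Z_I$. By biduality, the characteristic variety of $M$ contains the conormal variety of $\Delta_I$.

On the other hand, choose derivatives $u_1,\ldots,u_r$ of $u$ which generically form a basis of $W$. Any derivative of $u$ can be written as $\sum g_ju_j$, where the $g_j$ are ratios of determinants. They are single-valued, meromorphic on $V_0$ and homogeneous, hence rational. If $p_I=1$, their pole orders along $\Delta_I$ are bounded by the vanishing order of $\det(u_1,\ldots,u_r)$. Then $M$ is $\calO$-coherent at the generic point of $\Delta_I$, and its characteristic variety there is the zero section. This contradiction proves (2).

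The last paragraph also shows that $M\otimes\bC(V)$ has rank $\dim W$, so it is simple by Lemma \ref{lem:positive}(3). As $M$ is torsion free, a simple submodule $M_0$ agrees with $M$ generically. The support of $\widehat M_0$ is an orbit closure. If it is not $Z$, then a nonzero element of $M_0$ is a polynomial in some $f_i$. The values of this element span $W$, by irreducibility. So the monodromy in the direction of $V_i$ is trivial, contrary to Lemma \ref{lem:positive}(2).

Thus $M_0$ is the composition factor of $\tau_\mu$ whose Fourier transform has support $Z$. There is only one such factor and it has multiplicity one. Therefore $\mu$ determines the kernel of $\tau_\mu\otimes\bC(V)\to M\otimes\bC(V)$, and with it the span of the coordinates of $u$. This proves (3).
\end{proof}

\begin{remark}
For an irreducible representation $V=H^0(Y,L)$ satisfying \eqref{eq:N}, a uniformization forces $-K_Y=(\frac n2-\frac1p)L$ for an integer $p\geqslant2$. For the Pl\"ucker bundle on $\mathrm{Gr}(a,a+b)$ this means $(a-2)(b-2)=5$. The only solution is the Grassmannian $\mathrm{Gr}(3,10)$ of Debarre and Voisin \cite{DV}.
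\end{remark}

\section{Moduli of tuples of hypersurfaces in projective space}\label{sec:Pn}

From now on $Y=\bP^n$ with $n\geqslant2$, $G=\mathrm{SL}_{n+1}$ and $L_i=\calO(d_i)$, where $d_1\geqslant\cdots\geqslant d_k$. Put $d=\sum d_i$. A set $I$ is admissible if and only if $|I|=n+1$, or $|I|\leqslant n$ and $d_i\geqslant2$ for some $i\in I$. For this fact and for the degrees of $\Delta_I$ used below, see \cite{Ben, GKZ}. We abbreviate $\kappa_{\{1,2\}}$ to $\kappa_{12}$, and so on.

\subsection{Unipotent symmetries and integral weights}

\begin{lemma}\label{lem:nilpotent}
Suppose that a uniformization exists. If the degrees are $(1^j)$ then $j\geqslant n+3$, and if they are $(2,1^j)$ then $j\geqslant n+1$. In all cases \eqref{eq:N} holds.
\end{lemma}
\begin{proof}
The first assertion is the inequality $N\geqslant1$. Consider $(2,1^j)$ with $j\leqslant n$. The tuples with a common point have codimension at most one. Take this point to be $[1:0:\cdots:0]$ and write $f_1=cx_0x_n+q(x_1,\ldots,x_n)$. For the weights $(-1,0,\ldots,0,1)$, all monomials of all the $f_i$ have nonnegative weight. So these tuples are not stable for any $\vec t$, contrary to Definition \ref{def:unif}(1).

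Let $e\neq0$ be nilpotent and let $E=\bC^{n+1}$ be the space of linear forms. The conjugates of the line $\bC e$ form a family of dimension $\rk(e|E\otimes E)-1$. So \eqref{eq:N} follows if
$$\rk(e|V)\geqslant\rk(e|E\otimes E)+2\qquad\text{for all such }e.$$
The difference $2\rk(e|\Sym^2E)-\rk(e|E\otimes E)$ is additive over Jordan blocks, and equals $2\lfloor r/2\rfloor$ for a block of size $r$. This settles the case of two quadrics.

If $d_1\geqslant3$, then $V_1$ contains $\Sym^3E$ as an $e$-submodule. Put $\delta(E)=\rk(e|\Sym^3E)-\rk(e|E\otimes E)$. Any $e$-module $A$ embeds in $\Sym^2A$, so $\delta(A\oplus B)\geqslant\delta(A)+\delta(B)$. For blocks of size $1,\ldots,5$ we have $\delta=0,1,2,5,10$, and for Jordan type $(2,1)$ we have $\delta=2$. For a block of size $r\geqslant6$, the number of blocks in $\Sym^3E$ is the dimension of a middle weight space, which is at most $\binom{r+1}2$. This gives $\delta\geqslant r(r-1)(r-5)/6$. As $\dim E\geqslant3$, we always have $\delta(E)\geqslant2$.

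There remain $(1^j)$ and $(2,1^j)$. Linear forms annihilated by $e$ do not span $E$, a condition of codimension $j-n$. This settles $(1^j)$. For $(2,1^j)$, the linear forms have rank less than $n$ in codimension $2(j-n+1)\geqslant4$. If they have rank $n$, with common zero $p$, then $e=l\,\partial_p$ for a linear form $l$. In that case $ef_1=0$ means $\partial_pf_1=0$, which imposes $n+1\geqslant3$ conditions.
\end{proof}

\begin{lemma}\label{lem:integral}
If $\mu_i\in\bZ$, then $d_i>d_j$ for all $j\neq i$.
\end{lemma}
\begin{proof}
The coordinates of $u$ span an irreducible local subsystem $W^*$ of the twisted homology $H_n(\bP^n\setminus X)$. Let $X'=\sum_{j\neq i}X_j$. Since $\mu_i\in\bZ$, the coefficients extend over $X_i$, and we have the Gysin sequence
$$H_{n-1}(X_i\setminus X')\to H_n(\bP^n\setminus X)\to H_n(\bP^n\setminus X').$$
The last term does not depend on $f_i$. By Lemma \ref{lem:positive}(2), $W^*$ maps to zero in it, so $W^*$ is a subquotient of the first term.

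Let $j\neq i$ have maximal degree, and suppose that $d_j\geqslant d_i$. Take a general tuple $f$ and a general form $g$ of degree $d_j-d_i$. Replace $f_j$ by $f_j+sgf_i$, $s\in\bC$. This line is a general orbit of an additive group acting on $V$, so it is contained in $V_0$. The first term of the sequence is constant along it. By Lemma \ref{lem:positive}(1) the line maps into one $G$-orbit, so it misses $\Delta$.

However, there is an admissible $I$ with $j\in I$ and $i\notin I$. If $d_j\geqslant2$ we take $I=\{j\}$, and otherwise all degrees are one and $k\geqslant n+3$. The polynomial $\Delta_I$ involves $f_j$ but not $f_i$, and the products $gf_i$ span $V_j$. So $\Delta_I$ is nonconstant on the line and has a zero there, a contradiction.
\end{proof}

\subsection{The possible types}
By Theorem \ref{thm:periods} and Lemma \ref{lem:integral}, the weights of a uniformization satisfy $\mu_i>0$, $\sum d_i\mu_i=n+1$, and $\mu_j\notin\bZ$ for $j>1$. Moreover,
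\begin{equation}\label{eq:INT}
\kappa_I\in\{\tfrac12,\tfrac13,\tfrac14,\ldots\}
\end{equation}
for all admissible $I$ containing $1$, and for all admissible $I$ if $\mu_1\notin\bZ$. The latter case holds whenever $d_1=d_2$.

\begin{proposition}\label{prop:list}
A type with a uniformization appears in Table \ref{tab}. If $N\geqslant4$, then so do its weights.
\end{proposition}
\begin{proof}
\emph{Case 1: all $d_i=1$.} Averaging $\kappa_I=n-\mu_I\leqslant\frac12$ over the sets of size $n+1$ gives $(n+1)^2/k\geqslant n-\frac12$. For $k\geqslant n+4$ this forces $(n,k)=(2,6)$, with equality, so all $\mu_i=\frac12$. For $k=n+3$ it forces $n\leqslant5$. In that case the weights $\mu_i'=1-\mu_i$ have sum $2$, and $\kappa_I=1-\mu'_i-\mu'_j$, where $\{i,j\}$ is the complement of $I$. So $\mu_i'+\mu_j'\geqslant\frac12$ for all $i\neq j$. For $k=7,8$ it follows that all $\mu_i'$ lie in $(0,1)$, and the list in \cite[\S14]{DM} has one solution in each case, the one in the table.

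In the other cases $\{1\}$ is admissible. We write $\kappa=\kappa_1$, so $\mu_1=\frac n2-\kappa$.

\emph{Case 2: $n=2$ and $d_1\geqslant2$.} Here $\mu_1\notin\bZ$. Put $\nu_i=\mu_i-\frac12$. Then $\sum_{i\in I}\nu_i=\frac12-\kappa_I\geqslant0$ for admissible $I$, and $\sum d_i\nu_i=3-\frac d2$. In particular $\nu_i\geqslant0$ when $d_i\geqslant2$. Let $\nu$ be the sum of the $\nu_i$ over the lines. With three or more lines, averaging over triples gives $\nu\geqslant0$. With at most two, we have $\nu_1+\nu\geqslant0$. Either way $\sum d_i\nu_i\geqslant0$, so $d\leqslant6$.

If $d=6$, then $\nu_i=0$ whenever $d_i\geqslant2$, and $\nu=0$. The sets $\{1,j\}$ give $\nu_j\geqslant0$ for each line, so all $\mu_i=\frac12$.

Let $d\leqslant5$. The degrees $(3)$, $(5)$ and $(2,2)$ give $\kappa=0$, $\kappa=\frac25$ and $\kappa_{12}=0$ respectively, contrary to \eqref{eq:INT}. Lemma \ref{lem:nilpotent} removes $(2,1^j)$ for $j\leqslant2$. The remaining types are those in the table. For $N\geqslant4$ and $k\geqslant2$ the weights are found as follows.
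\begin{itemize}
\item For $(4,1)$, the weight $\mu_2=4\kappa-1$ is positive and not an integer, so $\kappa=\frac13$.
\item For $(3,2)$, we have $\kappa_2=1-\frac32\kappa\leqslant\frac12$, so $\kappa\in\{\frac12,\frac13\}$.
\item For $(3,1,1)$, we have $\kappa_{123}=1-2\kappa$ and $\kappa_{12}+\kappa_{13}=1-\kappa$. Up to relabeling, $(\kappa,\kappa_{12},\kappa_{13})$ is $(\frac13,\frac13,\frac13)$, $(\frac13,\frac16,\frac12)$ or $(\frac14,\frac14,\frac12)$.
\item For $(2,2,1)$, we have $\kappa_{12}=\kappa_1+\kappa_2-\frac12$ and $\kappa_{123}=1-\kappa_1-\kappa_2$. Up to relabeling, $(\kappa_1,\kappa_2)$ is $(\frac13,\frac13)$, $(\frac12,\frac14)$, $(\frac12,\frac13)$ or $(\frac12,\frac16)$. The last pair gives $\kappa_{13}=\frac23$ and is excluded.
\end{itemize}

\emph{Case 3: $n\geqslant3$ and $d_1\geqslant2$.} For $j>1$, the inequality $\kappa_{1j}=\kappa+\frac12-\mu_j\leqslant\frac12$ gives $\mu_j\geqslant\kappa$. If $\mu_1\notin\bZ$, then all other $X_j$ are hyperplanes. Indeed, otherwise $\mu_1,\mu_2\geqslant\frac{n-1}2$ and $\kappa_{12}\leqslant\frac{3-n}2\leqslant0$. Put
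$$s=\sum_{j>1}d_j\mu_j=n+1-d_1\Big(\frac n2-\kappa\Big).$$

If $d_1=2$, the degrees are $(2,1^j)$ with $j\geqslant n+1$, and $s=1+2\kappa$. Averaging $\kappa_I\leqslant\frac12$ over the sets formed by the quadric and $n$ hyperplanes gives
$$\frac{n}{n+1}(1+2\kappa)\geqslant\frac nj(1+2\kappa)\geqslant\kappa+\frac{n-1}2 .$$
As $\kappa\leqslant\frac12$, this forces $n=3$ and equality throughout. So $j=4$ and $\mu=(1,\frac12,\frac12,\frac12,\frac12)$.

If $d_1\geqslant3$, then $s\geqslant0$ leaves four possibilities for $(n,d_1)$.
\begin{itemize}
\item For $(3,4)$ and $(5,3)$ we get $\kappa=\frac12$ and $s=0$, so $k=1$.
\item For $(4,3)$ we have $s=3\kappa-1$. Either $\kappa=\frac13$ and $k=1$, or $\kappa=s=\frac12$ and there is one further hypersurface, a hyperplane.
\item For $(3,3)$ we have $s=3\kappa-\frac12$. If $k=1$ then $\kappa=\frac16$. If $\kappa=\frac12$ then $s=1$, and the degrees are $(3,2)$ or $(3,1,1)$ with $\mu_j=\frac12$ for $j>1$. If $k>1$ and $\kappa<\frac12$, then $s<2\kappa$ and the degrees are $(3,1)$. Now $\kappa_{12}=1-2\kappa$ gives $\kappa\in\{\frac13,\frac14\}$.\qedhere
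\end{itemize}
\end{proof}

\subsection{Construction of the uniformizations}

\begin{lemma}\label{lem:stable}
Suppose that $0<t_i<1$, $\sum d_it_i=n+1$, and $t_I:=\sum_{i\in I}t_i<\frac{n+|I|-1}2$ for all admissible $I$. Then the tuples which are not $\vec t$-stable have codimension at least two.
\end{lemma}
\begin{proof}
If $(\bP^n,\sum t_iX_i)$ is klt, the tuple is $\vec t$-stable, by \cite[\S10]{Hac} and \cite[Lemma 2.5]{GMZ}. This covers the tuples with simple normal crossings. At a general point of $\Delta_I$, with $r=|I|$, the hypersurfaces through the special point have local equations
$$x_1,\ \ldots,\ x_{r-1},\qquad x_1+\cdots+x_{r-1}+x_r^2+\cdots+x_n^2 .$$
At most two blow-ups give a log resolution. Each exceptional divisor has log discrepancy $n-t_I$ or $n+r-1-2t_I$, and both numbers are positive.
\end{proof}

\begin{proposition}\label{prop:exist}
Every weight system in Table \ref{tab} comes from a uniformization. For $N\geqslant4$ its monodromy lies in an arithmetic group over $\bZ$, $\bZ[i]$ or $\bZ[\zeta_3]$.
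\end{proposition}
\begin{proof}
Gale duality identifies the moduli space of $n+3$ hyperplanes with weights $\mu_i$ with that of $n+3$ points on $\bP^1$ with weights $1-\mu_i$. It also matches the discriminants. So these four cases follow from \cite{DM} and Lemma \ref{lem:stable}. We treat the others in three steps.

\emph{Step 1: stability.} For $n=2$ we apply Lemma \ref{lem:stable} with $\vec t=\mu$, and for $(3;2,1^4)$ we apply it with all $t_i=\frac23$. In the remaining cases $X_1$ is a quartic surface or a cubic of dimension two, three or four, and it is stable when it has at most one node. We take $\vec t=(1,\epsilon,\ldots,\epsilon)$ with $\epsilon$ small.

\emph{Step 2: the Hodge structure.} We exhibit a polarized variation with Hodge numbers $(1,N)$ over $\bZ[i]$ or $\bZ[\zeta_3]$, or $(1,N,1)$ over $\bZ$. Its top piece will be spanned by a solution $u$ of $\tau_\mu$, and its period map will be submersive.

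For $n=2$, take the twisted cohomology $H^2(\bP^2\setminus X)$. It is an eigenspace in the cohomology of a cyclic cover of degree dividing $4$ or $6$. By \cite[\S3]{EV} its Hodge pieces are $H^q(\bP^2,\bigwedge^qT(-\log X))$. For $q=0$ this is spanned by $f^{-\mu}\Omega$. For $q=1$ it is the tangent space to moduli, and the derivative of the period map is the resulting identification (cf.\ \cite[\S2]{YZ3}). For $q=2$ it is $H^2(\calO(3-d))$, which vanishes for $d\leqslant5$ and is a line for $d=6$.

For $n=3$ and $\mu_1=1$, take the residue of $f^{-\mu}\Omega$ on $X_1$. If $k=1$, use the primitive cohomology of the quartic. Otherwise the same computation applies to the double cover of $X_1$ branched along the other hypersurfaces. In these cases $u$ is holomorphic along $\Delta_I$ when $1\notin I$.

The six remaining weight systems come from cubic fourfolds $\{g=0\}$, where $v$ and $w$ are additional variables:
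$$\begin{array}{lll}
(2)\colon\ g=f_1, & (\tfrac53)\colon\ g=f_1+v^3, & (\tfrac43)\colon\ g=f_1+v^3+w^3,\\[4pt]
(\tfrac32,\tfrac12)\colon\ g=f_1+w^2f_2,\quad & (\tfrac76,\tfrac12)\colon\ g=f_1+w^2f_2+v^3,\quad & (\tfrac54,\tfrac14)\colon\ g=f_1+w^2f_2+v^2w.
\end{array}$$
Consider the finite group of diagonal substitutions in $v$ and $w$ which preserve $g$. Take the eigenspace of primitive cohomology containing the generator $\operatorname{Res}(\Omega/g^2)$ of $H^{3,1}$. Its $(2,2)$-part is the invariant part of the Jacobian ring in degree three, which is the tangent space to the moduli of tuples. It contains $H^{1,3}$ exactly when the character is real, that is, when $v$ does not occur. Differentiation under the integral sign and rescaling of the variables show that the periods solve $\tau_\mu$.

\emph{Step 3: the discriminant.} Put $p_I=1$ if $\mu_1\in\bZ$ and $1\notin I$, and $p_I=1/\kappa_I$ otherwise. We check that \eqref{eq:degree} holds. For $n=2$ we have
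$$\deg_i\Delta_{i}=3(d_i-1)^2,\qquad\deg_i\Delta_{ij}=d_j(2d_i+d_j-3),\qquad\deg_i\Delta_{ijl}=d_jd_l .$$
Using $\sum d_j\mu_j=3$, these give
$$\sum_I(1-\kappa_I)\deg_i\Delta_I=\Big(N+1+\frac{(d-4)(d-5)}2\Big)\mu_i+\frac{(d_i+d-3)(d_i+6-d)}2 .$$
This is \eqref{eq:degree} for $d=4,5$, and also for $d=6$, where $\mu_i=\frac12$. For $(3;3,1)$ the bidegrees of $\Delta_1$ and $\Delta_{12}$ are $(32,0)$ and $(12,12)$. In the other cases the orders $p_I>1$ are all equal, and the sum of the corresponding $\Delta_I$ has the following multidegree:
$$\begin{array}{cccccccc}
(3;4)&(3;3)&(4;3)&(5;3)&(3;3,2)&(3;3,1,1)&(3;2,1^4)&(4;3,1)\\ \hline
108&32&80&192&(66,33)&(60,18,18)&(32,14,\ldots,14)&(112,24).
\end{array}$$
Substitution gives \eqref{eq:degree} each time.

Periods are Nilsson germs \cite[II.7]{Del70}, so by Lemma \ref{lem:exponent} the map $u$ is holomorphic on the root covers. Hence
$$u^*\sigma=\varphi\prod_I\Delta_I^{1/p_I-1}\cdot\eta,$$
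where $\varphi$ is holomorphic on the root covers and not identically zero. The function $|\varphi|$ is single-valued, and by \eqref{eq:degree} it descends to $\calR_0$. So $\log|\varphi|$ is plurisubharmonic outside a subset of codimension two in $\calR$, and is therefore constant. Thus $[u]$ is a submersion from the root covers to the compact dual of $\calD$. Its image is open and lies in the closure of $\calD$, so it lies in $\calD$. This verifies Definition \ref{def:unif}.
\end{proof}

\subsection{Consequences}

\begin{corollary}\label{cor:arr}
Corollary \ref{cor:C} holds. It holds also for every linearization whose non-stable locus has codimension at least two.
\end{corollary}
\begin{proof}
The equal weights $t_i=(n+1)/k$ satisfy Lemma \ref{lem:stable}. A stable arrangement has no projective automorphisms, so the stable locus is a principal $\mathrm{PGL}_{n+1}$-bundle over a smooth quotient. Given an embedding as in the statement, $\calD\to\calD/\Gamma$ is a Galois cover over its image, branched in codimension one only along $\Delta$. Near a general point of $\Delta_I$ it is a root cover. Its inverse is then a uniformization, which contradicts Proposition \ref{prop:list}.
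\end{proof}

\begin{remark}
By Lemma \ref{lem:lift}, a uniformization pulls the automorphic line bundle back to $\calO(\mu_1,\ldots,\mu_k)$. For a plane quartic and two labeled lines this is proportional to $\calO(1,1,1)$. So the period map for labeled triples preserves the polarizations, as expected in \cite[\S3.7]{GMZ}.
\end{remark}

For $N\leqslant3$ we have classified the types but not the weights. For instance, $\mu=(\frac23,\frac12,\frac7{12},\frac7{12})$ satisfies \eqref{eq:INT} for a conic and three lines. The proof of Proposition \ref{prop:exist} gives a map to the three-dimensional ball, but it does not show that the monodromy is discrete.

\begin{question}
Is the monodromy group for these weights a lattice in $\mathrm{PU}(1,3)$?
\end{question}

\begin{thebibliography}{GRSSW}
\bibitem[ACT02]{ACT02} D.~Allcock, J.~Carlson and D.~Toledo, \emph{The complex hyperbolic geometry of the moduli space of cubic surfaces}, J. Algebraic Geom. 11 (2002).
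\bibitem[ACT11]{ACT11} D.~Allcock, J.~Carlson and D.~Toledo, \emph{The moduli space of cubic threefolds as a ball quotient}, Mem. Amer. Math. Soc. 209 (2011).
\bibitem[Ben12]{Ben} O.~Benoist, \emph{Degr\'es d'homog\'en\'eit\'e de l'ensemble des intersections compl\`etes singuli\`eres}, Ann. Inst. Fourier 62 (2012).
\bibitem[BK05]{BK} M.~Brion and S.~Kumar, \emph{Frobenius splitting methods in geometry and representation theory}, Birkh\"auser, 2005.
\bibitem[Bry86]{Bry} J.-L.~Brylinski, \emph{Transformations canoniques, dualit\'e projective, th\'eorie de Lefschetz, transformations de Fourier et sommes trigonom\'etriques}, Ast\'erisque 140--141 (1986).
\bibitem[CHL05]{CHL} W.~Couwenberg, G.~Heckman and E.~Looijenga, \emph{Geometric structures on the complement of a projective arrangement}, Publ. Math. IH\'ES 101 (2005).
\bibitem[Del70]{Del70} P.~Deligne, \emph{\'Equations diff\'erentielles \`a points singuliers r\'eguliers}, Lecture Notes in Math. 163, Springer, 1970.
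\bibitem[Del87]{Del87} P.~Deligne, \emph{Un th\'eor\`eme de finitude pour la monodromie}, in Discrete groups in geometry and analysis, Birkh\"auser, 1987.
\bibitem[DM86]{DM} P.~Deligne and G.~D.~Mostow, \emph{Monodromy of hypergeometric functions and non-lattice integral monodromy}, Publ. Math. IH\'ES 63 (1986).
\bibitem[DV10]{DV} O.~Debarre and C.~Voisin, \emph{Hyper-K\"ahler fourfolds and Grassmann geometry}, J. Reine Angew. Math. 649 (2010).
\bibitem[EV92]{EV} H.~Esnault and E.~Viehweg, \emph{Lectures on vanishing theorems}, Birkh\"auser, 1992.
\bibitem[GKZ94]{GKZ} I.~Gelfand, M.~Kapranov and A.~Zelevinsky, \emph{Discriminants, resultants, and multidimensional determinants}, Birkh\"auser, 1994.
\bibitem[GMZ17]{GMZ} P.~Gallardo, J.~Martinez-Garcia and Z.~Zhang, \emph{Compactifications of the moduli space of plane quartics and two lines}, arXiv:1708.08420.
\bibitem[Got69]{Got} E.~Gottschling, \emph{Reflections in bounded symmetric domains}, Comm. Pure Appl. Math. 22 (1969).
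\bibitem[GRSSW]{GRSSW} P.~G\"orlach, T.~Reichelt, C.~Sevenheck, A.~Steiner and U.~Walther, \emph{Tautological systems, homogeneous spaces and the holonomic rank problem}, arXiv:2211.05356.
\bibitem[GSSZ13]{GSSZ} R.~Gerkmann, M.~Sheng, D.~van Straten and K.~Zuo, \emph{On the monodromy of the moduli space of Calabi--Yau threefolds coming from eight planes in $\bP^3$}, Math. Ann. 355 (2013).
\bibitem[Hac04]{Hac} P.~Hacking, \emph{Compact moduli of plane curves}, Duke Math. J. 124 (2004).
\bibitem[HLZ13]{HLZ} A.~Huang, B.~Lian and X.~Zhu, \emph{Period integrals and the Riemann--Hilbert correspondence}, arXiv:1303.2560.
\bibitem[Hot98]{Hot} R.~Hotta, \emph{Equivariant D-modules}, arXiv:math/9805021.
\bibitem[Kon00]{Kon} S.~Kond\=o, \emph{A complex hyperbolic structure for the moduli space of curves of genus three}, J. Reine Angew. Math. 525 (2000).
\bibitem[Laz09]{Laz09} R.~Laza, \emph{Deformations of singularities and variation of GIT quotients}, Trans. Amer. Math. Soc. 361 (2009).
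\bibitem[Laz10]{Laz10} R.~Laza, \emph{The moduli space of cubic fourfolds via the period map}, Ann. of Math. 172 (2010).
\bibitem[Loo09]{Loo09} E.~Looijenga, \emph{The period map for cubic fourfolds}, Invent. Math. 177 (2009).
\bibitem[LPZ17]{LPZ} R.~Laza, G.~Pearlstein and Z.~Zhang, \emph{On the moduli space of pairs consisting of a cubic threefold and a hyperplane}, arXiv:1710.08056.
\bibitem[LS07]{LS} E.~Looijenga and R.~Swierstra, \emph{The period map for cubic threefolds}, Compos. Math. 143 (2007).
\bibitem[LSY11]{LSY} B.~Lian, R.~Song and S.-T.~Yau, \emph{Period integrals and tautological systems}, arXiv:1105.2984.
\bibitem[Mes72]{Mes} M.~Meschiari, \emph{On the reflections in bounded symmetric domains}, Ann. Scuola Norm. Sup. Pisa 26 (1972).
\bibitem[MSY92]{MSY} K.~Matsumoto, T.~Sasaki and M.~Yoshida, \emph{The monodromy of the period map of a $4$-parameter family of $K3$ surfaces and the hypergeometric function of type $(3,6)$}, Internat. J. Math. 3 (1992).
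\bibitem[NM26]{NM} R.~Nakano and H.~Matsukawa, \emph{Weighted configurations and the nonexistence of arithmetic ball quotient compactifications}, arXiv:2610.23228.
\bibitem[Pha11]{Pha} F.~Pham, \emph{Singularities of integrals}, Springer, 2011.
\bibitem[Sha80]{Sha} J.~Shah, \emph{A complete moduli space for $K3$ surfaces of degree $2$}, Ann. of Math. 112 (1980).
\bibitem[SXZ14]{SXZ} M.~Sheng, J.~Xu and K.~Zuo, \emph{The monodromy groups of Dolgachev's CY moduli spaces are Zariski dense}, arXiv:1407.0833.
\bibitem[SYY97]{SYY} T.~Sasaki, K.~Yamaguchi and M.~Yoshida, \emph{On the rigidity of differential systems modelled on Hermitian symmetric spaces and disproofs of a conjecture concerning modular interpretations of configuration spaces}, Adv. Stud. Pure Math. 25 (1997).
\bibitem[YZ18a]{YZ1} C.~Yu and Z.~Zheng, \emph{Moduli spaces of symmetric cubic fourfolds and locally symmetric varieties}, arXiv:1806.04873.
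\bibitem[YZ18b]{YZ2} C.~Yu and Z.~Zheng, \emph{Moduli of nodal sextic curves via periods of $K3$ surfaces}, arXiv:1809.06589.
\bibitem[YZ24]{YZ3} C.~Yu and Z.~Zheng, \emph{Calabi--Yau varieties via cyclic covers, and complex hyperbolic structures for their moduli spaces}, arXiv:2401.04006.
\end{thebibliography}

\end{document}
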